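\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\gap}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\Leb}{Leb}

\numberwithin{equation}{section}
\theoremstyle{definition}
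\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation*}{Notation}

\title{The intersection exponent and cut times for the Lorentz gas and nonuniformly hyperbolic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two independent trajectories of a planar periodic Lorentz gas with finite horizon, started far enough apart, avoid each other up to time $t$ with probability asymptotic to $c\,t^{-5/8}$, $c>0$. For a single trajectory of length $t$, the mean measure of the set of coarse-grained cut times is asymptotic to $c\,t^{3/8}$. The exponents are the same for planar Birkhoff integrals of nonuniformly hyperbolic flows with return time in $L^p$, $p>9/4$. The flow need not be mixing.
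\end{abstract}

\section{Introduction}

Two planar Brownian motions issued from distinct points stay disjoint up to time $t$ with probability of order $t^{-5/8}$. The exponent was predicted by Duplantier and Kwon~\cite{DK} and established by Lawler, Schramm and Werner~\cite{LSW}; the estimate up to constants is due to Lawler~\cite{LawBM}. Many chaotic flows satisfy a weak invariance principle (WIP), and this paper asks whether they obey the same law. The WIP cannot decide this. The event has vanishing probability, and it constrains the trajectories at every scale between $1$ and $\sqrt t$.

For independent increments the question has a long history. Equality of the random walk and Brownian exponents was shown in~\cite{BL,CrM}. For simple random walk, estimates up to constants and the order of the number of cut times are in~\cite{LawRW,LP}, the conditioned pair was constructed in~\cite{Shi}, and sharp asymptotics were obtained in~\cite{GLPS}. These proofs rely on the Markov property of the walk.

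Much less is available for dynamical systems. Dolgopyat, Sz\'asz and Varj\'u~\cite{DSV} studied return and hitting times for the planar Lorentz gas, and P\`ene~\cite{Pen} studied the number of its self-intersections. Grama, Quint and Xiao~\cite{GQX} found the probability that a real Birkhoff sum over a subshift of finite type stays positive, on average over the starting point. In the last problem, as for random walks in cones~\cite{DW}, the obstacle is fixed and the relevant harmonic function is explicit. In ours, each trajectory is an obstacle for the other and the harmonic function lives on a space of pairs of paths. To our knowledge, the intersection exponent had not been determined for any hyperbolic flow, even up to a factor $t^{o(1)}$.

We obtain the order $t^{-5/8}$ for nonuniformly hyperbolic flows, and exact asymptotics for almost every starting displacement. We also treat the past and the future of one orbit. The main example is the Lorentz gas with finite horizon, for which there are no exceptional displacements. Writing $Z(t)\in\R^2$ for the position of the particle, we show that for all large $a$
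\[
\E\Leb\{u\in[a,t-a]:Z[0,u-a]\cap Z[u+a,t]=\emptyset\}\sim c_a\,t^{3/8},\qquad c_a>0.
\]

Our starting point is the method by which Paviato~\cite{Pav}, building on~\cite{Gor,KKM}, obtained rates in the multidimensional WIP for flows. One writes the observable as a martingale difference plus a coboundary, decomposes the square of the martingale part in the same way, and feeds the result into a coupling theorem of~\cite{CDM}. This gives a polynomial rate with no mixing assumption on the flow. The use we make of it is that a polynomial rate is \emph{summable over dyadic scales}. We replace the dynamics by Brownian motion one scale at a time, and show that each replacement has a small error relative to the probability of having survived so far. Comparison scale by scale is familiar from the random walk papers~\cite{LawRW,LP,Shi,GLPS}. Here the Markov property is replaced by a resampling argument on the Bernoulli extension of~\cite{Kor,CDKM}.

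The paper is arranged as follows. Section~\ref{sec:setup} contains the setting and the theorems. Section~\ref{sec:dec} gives the two decompositions and derives an approximate Markov property from them. Section~\ref{sec:BM} concerns Brownian motion only. Section~\ref{sec:flows} proves the theorems for general flows, and Section~\ref{sec:lorentz} treats the Lorentz gas.

\begin{notation*}
The constants $C,c>0$ may change from line to line, and the exponents $\alpha,\delta\in(0,\frac12]$ may be decreased finitely many times. We write $\|\cdot\|_r$ for the $L^r$ norm, $\|\cdot\|$ for the uniform norm of a path or a pair of paths, and $w[t,t']$ for the range of a path $w$ on $[t,t']$. Throughout, $\xi=5/4$.
\end{notation*}

\section{Setup and main results}\label{sec:setup}

\subsection{Nonuniformly hyperbolic flows}

Let $\Psi_t\colon M\to M$ be a flow or a semiflow with a cross-section $X\subset M$. The return time $r\colon X\to(0,\infty)$ is assumed bounded and bounded away from zero, and the return map $Tx=\Psi_{r(x)}x$ preserves a probability measure $\mu$. Let $\nu$ be the invariant probability measure on $M$ obtained by suspending $\mu$.

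A \emph{Bernoulli tower} is built from a countable probability space $\cA$ and an integrable function $h\colon\cA\to\Z^+$. Give $\Omega=\cA^\Z$ the product measure and the left shift $\sigma$, and write $h_j=h(\omega_j)$. The tower is $\Delta=\{(\omega,\ell):0\le\ell<h_0\}$, with the normalised product of this measure and counting measure. Its map increases $\ell$ by one, except that $(\omega,h_0-1)\mapsto(\sigma\omega,0)$. We write $\omega\sim_n\omega'$ if $\omega_j=\omega_j'$ for $|j|\le n$.

\begin{definition}
The flow has \emph{order $p$} if there are a Bernoulli tower with $h\in L^p$, a measure-preserving semiconjugacy $\pi\colon\Delta\to X$, and $\theta\in(0,1)$ such that
\[
|r(\pi(\omega,\ell))-r(\pi(\omega',\ell))|\le C\theta^n\qquad\text{whenever }\omega\sim_n\omega'.
\]
For $u\in[0,1)$ and $x=\pi(\omega,\ell)$, put $\Pi(\omega,\ell,u)=\Psi_{ur(x)}x$. A bounded measurable $v\colon M\to\R^2$ is \emph{regular} if, for some $\eta\in(0,1]$ and after increasing $\theta$ if necessary,
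\[
|v(\Pi(\omega,\ell,u))-v(\Pi(\omega',\ell,u'))|\le C(\theta^n+|u-u'|^\eta)\qquad\text{whenever }\omega\sim_n\omega'.
\]
\end{definition}

This covers the usual examples, by the following result of~\cite[Section 2]{CDKM}, which extends~\cite{Kor}. If $T$ is nonuniformly hyperbolic in the sense of Young with inducing time in $L^p$, then it is a factor of a Bernoulli tower with $h\in L^p$, and $d(\pi(\omega,\ell),\pi(\omega',\ell))\le C\theta^n$ for $\omega\sim_n\omega'$. Hence a Lipschitz flow with H\"older return time over such a map has order $p$, and H\"older observables are regular. Axiom A flows have order $p$ for every $p$. Suspensions of intermittent maps with a neutral fixed point of the form $x+x^{1+\gamma}$ have order $p$ for $p<1/\gamma$.

\subsection{Results for flows}

Fix regular $v,b\colon M\to\R^2$ with $\int v\,d\nu=0$; the choice $b=0$ is allowed. For $\zeta\in M$ define
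\[
Z_\zeta(t)=b(\zeta)+\int_0^tv(\Psi_u\zeta)\,du .
\]
If $p>2$, this process satisfies the WIP on $(M,\nu)$ (see~\cite{MV,KM}), with a covariance matrix $\Sigma$. For $x\in\R^2$ let
\[
\cP_x(t)=(\nu\times\nu)\bigl\{(\zeta,\zeta'):(x+Z_\zeta[0,t])\cap Z_{\zeta'}[0,t]=\emptyset\bigr\}.
\]
For two standard Brownian motions the corresponding probability is asymptotic to $\kappa|x|^{5/4}t^{-5/8}$, with a universal $\kappa>0$ (see Proposition~\ref{prop:BMlimit}).

\begin{theorem}\label{thm:two}
Suppose that the flow has order $p>9/4$ and that $\det\Sigma\ne0$.
\begin{enumerate}[(i)]
\item There is $C>0$ such that $\cP_x(t)\le C(1+|x|)^{5/4}t^{-5/8}$ for all $x\in\R^2$, $t\ge1$.
\item Both $\liminf_{t\to\infty}t^{5/8}\cP_x(t)$ and $\limsup_{t\to\infty}t^{5/8}\cP_x(t)$ are equal to
\[
(\kappa+o(1))\,|\Sigma^{-1/2}x|^{5/4}\qquad\text{as }|x|\to\infty.
\]
In particular, they are positive for all large $|x|$.
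\item For Lebesgue almost every $x$, the limit $\lim_{t\to\infty}t^{5/8}\cP_x(t)$ exists.
\end{enumerate}
\end{theorem}

If the flow is invertible, $Z_\zeta$ is defined on all of $\R$. For $a>0$ let
\begin{align*}
\cQ_a(t_1,t_2)&=\nu\{\zeta:Z_\zeta[a,t_1]\cap Z_\zeta[-t_2,-a]=\emptyset\},\\
\cN_a(t)&=\int_M\Leb\{u\in[a,t-a]:Z_\zeta[0,u-a]\cap Z_\zeta[u+a,t]=\emptyset\}\,d\nu(\zeta).
\end{align*}
Thus $\cN_a(t)$ is the mean measure of the set of times $u$ such that deleting the window $(u-a,u+a)$ cuts the trajectory in two.

\begin{theorem}\label{thm:one}
Suppose in addition that the flow is invertible. For every sufficiently large $a$ there are $c,C>0$ such that, for all large $t$,
\[
c\,t^{-5/8}\le\cQ_a(t,t)\le C\,t^{-5/8}\qquad\text{and}\qquad c\,t^{3/8}\le\cN_a(t)\le C\,t^{3/8}.
\]
\end{theorem}

\subsection{Results for the Lorentz gas}

Consider a $\Z^2$-periodic array of convex scatterers with disjoint closures, whose boundaries are $C^3$ with nonvanishing curvature. Assume that free flights are bounded. Let $\Psi_t$ be the billiard flow on the torus, $\nu$ the Liouville measure, $T$ the collision map and $v$ the velocity. Choose one lift to the plane of each scatterer on the torus. Let $b(\zeta)$ be the position of the lift of $\zeta$ whose last collision was with a chosen scatterer. Then $Z_\zeta$ is the trajectory of a Lorentz particle.

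The map $T$ has a Young tower with exponential tails~\cite{You}. The free flight time, the collision point and the outgoing velocity are dynamically H\"older~\cite{CM}, so their lifts to the Bernoulli tower satisfy the bounds above. Hence the flow has order $p$ for every $p$, and $v,b$ are regular. Also $\int v\,d\nu=0$ and $\det\Sigma\neq0$~\cite{BSC}.

\begin{theorem}\label{thm:lorentz}
For the Lorentz gas with finite horizon, the limits
\[
\lim_{t\to\infty}t^{5/8}\cP_x(t),\qquad\lim_{t\to\infty}t^{5/8}\cQ_a(t,\lambda t),\qquad\lim_{t\to\infty}t^{-3/8}\cN_a(t)
\]
exist and are finite for every $x\in\R^2$, $a>0$ and $\lambda>0$. They are positive when $|x|$ and $a$ are large enough.
\end{theorem}

\begin{remark}
We do not claim positivity for small $|x|$ or small $a$; this depends on the local geometry of the trajectories. The bound $p>9/4=1+\xi$ appears because, under $\nu$, the first excursion through the tower is size-biased and only has a moment of order $p-1$.
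\end{remark}

\section{Martingale-coboundary decompositions and decoupling}\label{sec:dec}

From now on we assume without loss that $p\in(9/4,3)$, and we put $s=p-1\in(\xi,2)$.

\subsection{Primary and secondary decompositions}

We call one passage through the tower a \emph{lap}. Its duration and its shape are
\[
\varphi(\omega)=\sum_{\ell<h_0}r(\pi(\omega,\ell)),\qquad
\Gamma_\omega(u)=\int_0^{u\varphi(\omega)}v(\Psi_t\pi(\omega,0))\,dt,\quad u\in[0,1].
\]
The displacement $v'(\omega)=\Gamma_\omega(1)$ has mean zero. We have
\begin{equation}\label{eq:tame}
\varphi(\omega)+\|\Gamma_\omega\|\le Ch_0,\qquad
|\varphi(\omega)-\varphi(\omega')|+\|\Gamma_\omega-\Gamma_{\omega'}\|\le Ch_0\theta^n\quad\text{if }\omega\sim_n\omega'.
\end{equation}
For the second bound, match the points $\Pi(\omega,\ell,u)$ and $\Pi(\omega',\ell,u)$. The times at which they are reached differ by at most $Ch_0\theta^n$, and so do the integrals of $v$ up to those times. It remains to use that $v$ is bounded.

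Let $\cF_n$ be generated by $(\omega_j)_{j\le n}$. For $r\ge1$, let $\cH^r$ consist of the $\Phi\in L^r(\Omega)$ for which $\|\Phi-\E[\Phi|\omega_{-k},\dots,\omega_k]\|_r$ decays exponentially in $k$. By~\eqref{eq:tame}, $v',\varphi\in\cH^p$. By H\"older's inequality, a product of two elements of $\cH^p$ lies in $\cH^{p/2}$.

\begin{proposition}\label{prop:gordin}
If $\Phi\in\cH^r$ has mean zero, then $\Phi=m+\chi\circ\sigma-\chi$, where $\chi\in L^r$, and $m\in\cH^r$ is $\cF_0$-measurable with $\E[m|\cF_{-1}]=0$.
\end{proposition}

\begin{proof}
Write $\Phi_j=\Phi\circ\sigma^j$. By independence of the coordinates, $\|\E[\Phi_j|\cF_{-1}]\|_r$ decays exponentially as $j\to\infty$, and $\|\Phi_j-\E[\Phi_j|\cF_{-1}]\|_r$ does so as $j\to-\infty$. Hence the series
\[
\chi=\sum_{j<0}\bigl(\Phi_j-\E[\Phi_j|\cF_{-1}]\bigr)-\sum_{j\ge0}\E[\Phi_j|\cF_{-1}],\qquad
m=\sum_{j\in\Z}\bigl(\E[\Phi_j|\cF_0]-\E[\Phi_j|\cF_{-1}]\bigr)
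\]
converge exponentially fast in $L^r$, and $\chi\circ\sigma-\chi=\Phi-m$. Conditioning on $\omega_{-k},\dots,\omega_k$ commutes with conditioning on $\cF_0$ or $\cF_{-1}$. So it changes each term of $m$ with $|j|\le k/2$ by an amount exponentially small in $k$. The other terms have an exponentially small sum. Thus $m\in\cH^r$.
\end{proof}

We apply this twice. The \emph{primary} and \emph{secondary} decompositions are
\begin{equation}\label{eq:two}
v'=m+\chi\circ\sigma-\chi\ \text{ in }L^p,\qquad
mm^T-\Sigma_0=\breve m+\breve\chi\circ\sigma-\breve\chi\ \text{ in }L^{p/2},
\end{equation}
where $\Sigma_0=\E[mm^T]$. They are combined with the following theorem~\cite[Theorem 2.3(2) and Remark 2.4]{CDM}, as in~\cite[Section 3]{Pav}.

\begin{theorem}[Cuny, Dedecker, Merlev\`ede]\label{thm:CDM}
Let $p\in(2,3)$, and let $M_n=d_1+\dots+d_n$, where $(d_k)$ is a stationary sequence of vector-valued martingale differences in $L^p$ for the filtration $(\cF_k)$. Suppose that
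\[
\sum_{n\ge1}n^{p/2-3}\bigl\|\E[M_nM_n^T|\cF_0]-\E[M_nM_n^T]\bigr\|_{p/2}<\infty.
\]
Then for every $N\ge2$ there is a coupling with a Brownian motion $W$ of covariance $\E[d_1d_1^T]$ such that $\E\max_{k\le N}|M_k-W(k)|\le CN^{1/p}(\log N)^{(p-1)/(2p)}$.
\end{theorem}

Define on $\Omega$ the path parametrised by laps:
\[
S(k+u)=\sum_{j=0}^{k-1}v'\circ\sigma^j+\Gamma_{\sigma^k\omega}(u),\qquad k\in\Z_{\ge0},\ u\in[0,1].
\]

\begin{proposition}\label{prop:rate}
There is $\delta>0$ such that, for every $N\ge2$, the path $S$ can be coupled with a Brownian motion $W$ of covariance $\Sigma_0$ so that
$\|\sup_{t\le N}|S(t)-W(t)|\|_2\le CN^{1/2-\delta}$.
\end{proposition}

\begin{proof}
Take $d_k=m\circ\sigma^k$. The mixed terms in $M_nM_n^T$ have zero conditional mean, so the secondary decomposition gives
\[
\E[M_nM_n^T|\cF_0]-n\Sigma_0=\E[\breve\chi\circ\sigma^{n+1}-\breve\chi\circ\sigma|\cF_0].
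\]
This is bounded in $L^{p/2}$, and Theorem~\ref{thm:CDM} applies. By the primary decomposition, $S$ differs from the martingale on $[0,N]$ by at most $C\max_{k\le N+1}(|\chi|\circ\sigma^k+h_k)$, whose $L^p$ norm is $O(N^{1/p})$. The largest oscillation of $W$ over $N$ unit intervals has mean $O(\log N)$. So $\sup_{t\le N}|S-W|$ has $L^1$ norm $O(N^{1/p}\log N)$. By Burkholder's inequality its $L^p$ norm is $O(N^{1/2})$. Interpolate between these two bounds.
\end{proof}

Proposition~\ref{prop:rate} and the ergodic theorem for $\varphi$ show that $\Sigma=\Sigma_0/\E\varphi$. Linear maps preserve intersections. So, after a linear change of space and of time, we assume that
\[
\E\varphi=1,\qquad\Sigma=\Sigma_0=I.
\]

\subsection{The two legs}

Sample $(\omega,\ell)$ from $\Delta$ and $u$ uniformly from $[0,1)$. The coordinates $\omega_j$, $j\ne0$, are i.i.d.\ and independent of $(\omega_0,\ell,u)$, while $h_0\in L^s$. After weighting by the density $\varrho=r(\pi(\omega,\ell))/\int r\,d\mu$, the point $\zeta=\Pi(\omega,\ell,u)$ has law $\nu$. Note that $c\le\varrho\le C$.

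The \emph{forward clock} $\beta$ is the piecewise linear function such that $\beta(0)=0$, $\beta(1)$ is the time left in the current lap, and $\beta(k+1)-\beta(k)=\varphi\circ\sigma^k$ for $k\ge1$. The \emph{backward clock} is defined in the same way from the time already spent in the current lap and from $\varphi\circ\sigma^{-k}$. We treat two cases together. Each has a pair of \emph{legs} $w=(w^1,w^2)$, a weight $\varrho$ and an initial scale $n_*$.

\begin{description}
\item[Case A (two orbits).] Take two independent samples with forward clocks $\beta^1,\beta^2$, and let $\varrho$ be the product of their weights. Put
\[
w^1(t)=x+Z_{\zeta^1}(\beta^1(t)),\qquad w^2(t)=Z_{\zeta^2}(\beta^2(t)),\qquad n_*=2+\lceil\eps_0|x|^2\rceil.
\]
Here $\eps_0\in(0,1]$ is a parameter, equal to $1$ unless stated otherwise.
\item[Case B (one orbit).] Take one sample, with forward clock $\beta^1$ and backward clock $\beta^2$. Put
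\[
w^1(t)=Z_\zeta(\max\{a,\beta^1(t)\}),\quad w^2(t)=Z_\zeta(-\max\{a,\beta^2(t)\}),\quad n_*=2+\lceil a/\inf r\rceil.
\]
Then $\beta^i(n_*)\ge a$ always.
\end{description}

Let $\omega^i$ be the sequence driving leg $i$. In Case B, $\omega^1=\omega$ and $\omega^2_j=\omega_{-j}$. The laps of the second leg are then the reversed curves $\Gamma(1-\cdot)-\Gamma(1)$. They satisfy~\eqref{eq:tame} as functions of $\omega^2$, and have the same limiting covariance. In both cases the variables $\omega^i_j$, $j\ge1$, $i=1,2$, are i.i.d. Moreover,
\begin{equation}\label{eq:incr}
w^i(n+t)-w^i(n)=S^i(t)(\sigma^n\omega^i)\qquad(n\ge n_*,\ t\ge0),
\end{equation}
where $S^i$ is the path $S$ or its reversed version.

Replacing $\omega^i_0$ by a sample from $\cA$ changes the laps $j\ge1$ by at most $C\sum_{j\ge1}\theta^jh(\omega^i_j)$ in total. Since $h_0\in L^s$, Proposition~\ref{prop:rate} and Proposition~\ref{prop:gordin} for $\varphi-1$ give
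\begin{equation}\label{eq:moments}
\Bigl\|\sup_{t\le n}|w^i(t)-x^i|\Bigr\|_s\le C\sqrt n\quad(n\ge n_*),\qquad\|\beta^i(t)-t\|_s\le C\sqrt t\quad(t\ge1).
\end{equation}
Here $x^1=x$ in Case A, and $x^i=0$ otherwise. The constant does not depend on $x$, $a$ or $\eps_0$.

\subsection{Decoupling}

The next statement replaces the Markov property. Let $k_n=\lceil(\log n)^2\rceil$.

\begin{proposition}\label{prop:decouple}
Fix $\Lambda\ge1$ and let $n\ge n_*$. On an enlarged probability space there are a copy $(\wt\varrho,\wt w)$ of $(\varrho,w)$, a pair $W$ of independent standard planar Brownian motions, and variables $D,D'\ge0$, such that $(W,D')$ is independent of $(\wt\varrho,\wt w)$ and
\begin{enumerate}[(a)]
\item $\bigl\||\varrho-\wt\varrho|+\max_i\sup_{t\le n}|w^i(t)-\wt w^i(t)|\bigr\|_s\le Cn\theta^{k_n}$;
\item $\max_i\sup_{t\le\Lambda n}|w^i(n+t)-w^i(n)-W^i(t)|\le D+D'$;
\item $\|D\|_2\le Ck_n$ and $\|D'\|_2\le Cn^{1/2-\delta}$.
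\end{enumerate}
The constants do not depend on $x$ or $a$.
\end{proposition}

\begin{proof}
Let $N=n+k_n$. Define $(\wt\varrho,\wt w)$ by replacing all $\omega^i_j$, $j>N$, with fresh independent samples. Each of the first $n$ laps of either leg sees the same coordinates up to distance $k_n$. By~\eqref{eq:tame}, the clocks and the paths change on $[0,n]$ by at most $C\theta^{k_n}\sum_i\sum_{0\le j<n}h(\omega^i_j)$. The weight changes by at most $C\theta^{k_n}$. This gives (a).

Let $\widehat\omega^i$ agree with $\omega^i$ for $j>N$ and consist of further fresh samples for $j\le N$. Then $\widehat\omega^1$, $\widehat\omega^2$ and $(\wt\varrho,\wt w)$ are independent, and each $\widehat\omega^i$ has the product law. By~\eqref{eq:tame}, the paths $S^i(\cdot)(\sigma^n\omega^i)$ and $S^i(\cdot)(\sigma^n\widehat\omega^i)$ differ uniformly by at most
\[
D=C\sum_{i=1,2}\Bigl(\sum_{j=n}^{N}\bigl(h(\omega^i_j)+h(\widehat\omega^i_j)\bigr)+\sum_{j>N}\theta^{j-N}h(\omega^i_j)\Bigr),
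\]
and $\|D\|_2\le Ck_n$. Use Proposition~\ref{prop:rate} and independent extra randomness to couple $S^i(\cdot)(\sigma^n\widehat\omega^i)$ with $W^i$ on $[0,\Lambda n]$. Let $D'$ be the larger of the two errors, and conclude by~\eqref{eq:incr}.
\end{proof}

\section{Estimates for Brownian motion}\label{sec:BM}

The value of the exponent enters only through the following result~\cite{LawBM,LSW}.

\begin{theorem}[Lawler; Lawler, Schramm, Werner]\label{thm:LSW}
Let $W^1,W^2$ be independent standard planar Brownian motions and $|e|=1$. There are $c,C>0$ such that for all $t\ge1$
\[
ct^{-\xi/2}\le\PP\bigl((e+W^1[0,t])\cap W^2[0,t]=\emptyset\bigr)\le Ct^{-\xi/2}.
\]
\end{theorem}

\subsection{Configurations}

Let $\cS$ be the set of \emph{configurations} $\gamma=(K^1,z^1;K^2,z^2)$, where $K^i\subset\R^2$ is compact and connected and $z^i\in K^i$. The distance $d(\gamma,\gamma')$ is the largest of the two Hausdorff distances and the two distances between marked points. Put $|\gamma|=\max\{|y|:y\in K^1\cup K^2\}$. The sets $\{|\gamma|\le R\}$ are compact. Let $\cD=\{\gamma:K^1\cap K^2=\emptyset\}$ and $\gamma^x=(\{x\},x;\{0\},0)$.

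For continuous paths $w^i\colon[0,t_i]\to\R^2$ starting at $0$, put $K^i_w=K^i\cup(z^i+w^i[0,t_i])$ and
\begin{gather*}
\gamma\oplus w=\bigl(K^1_w,z^1+w^1(t_1);K^2_w,z^2+w^2(t_2)\bigr),\\
\sep(\gamma,w)=\min_{i=1,2}\dist\bigl(z^i+w^i[0,t_i],K_w^{3-i}\bigr).
\end{gather*}
With $W^i$ restricted to $[0,t_i]$, define
\[
L_{t_1,t_2}f(\gamma)=\E[f(\gamma\oplus W);\ \sep(\gamma,W)>0],\qquad q_{t_1,t_2}=L_{t_1,t_2}1.
\]
The Markov property and scaling give
\[
L_{t,t}\,q_{t_1,t_2}=q_{t+t_1,t+t_2},\qquad q_{R^2t_1,R^2t_2}(R\gamma)=q_{t_1,t_2}(\gamma).
\]
By Theorem~\ref{thm:LSW},
\begin{equation}\label{eq:qupper}
q_{t_1,t_2}(\gamma)\le C|\gamma|^\xi t_1^{-\xi/2}\qquad(0<t_1\le t_2).
\end{equation}
When both paths run for time $t$, we write $\gamma(t)=\gamma\oplus W$ and $A_t=\{\sep(\gamma,W)>0\}$.

\begin{lemma}\label{lem:BMmoment}
For $t\ge1$ we have $\E[(\sqrt t+|\gamma(t)|)^s;A_t]\le C(1+|\gamma|)^st^{(s-\xi)/2}$.
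\end{lemma}

\begin{proof}
The term $\sqrt t$ is handled by~\eqref{eq:qupper}. Let $\tau_0=0$ and $\tau_j=2^{j-1}$ for $j\ge1$. Then $|\gamma(t)|\le|\gamma|+\sum_{\tau_j<t}O_j$, where $O_j$ is the oscillation of $W$ on $[\tau_j,\tau_{j+1}]$. This is independent of $A_{\tau_j}\supset A_t$, where $A_0$ is read as the sure event. So $\|O_j\one_{A_t}\|_s\le C(1+|\gamma|)2^{j(1-\xi/s)/2}$. Sum over $j$, using $s>\xi$.
\end{proof}

\subsection{Stability of intersections}

Say that $(\gamma,w)$ is \emph{$\eps$-stable} if one of the following holds:
\begin{description}
\item[(far)] $\sep(\gamma,w)>10\eps$;
\item[(cross)] $\sep(\gamma',w')=0$ whenever $d(\gamma,\gamma')\le\eps$ and $\|w-w'\|\le\eps$.
\end{description}
In either case, such a perturbation does not affect whether $\sep$ is positive.

\begin{lemma}\label{lem:stable}
Fix $\Lambda\ge1$. There are $C,\alpha>0$ such that, for all $t_1,t_2\in[1,\Lambda]$, $\gamma\in\cS$ and $\eps>0$, the pair $(\gamma,W)$ is $\eps$-stable outside an event of probability at most $C\eps^\alpha$.
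\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. We first show that the hitting time $\tau$ of any closed set satisfies
\begin{equation}\label{eq:hit}
\PP(t-\rho<\tau\le t)\le C\sqrt\rho\qquad\text{for $t\ge1$ and small }\rho>0,
\end{equation}
whatever the starting point. Let $1\le j\le J=\lfloor\rho^{-1/2}\rfloor$. On the event in~\eqref{eq:hit}, the path restarted at time $\frac12-j\rho$ has its hitting time in $I_j=(t-\frac12+(j-1)\rho,\,t-\frac12+j\rho]$. The laws of the position at times $\frac12-j\rho$ and $\frac12$ differ by at most $Cj\rho$ in total variation. So the probability is at most $\PP'(\tau\in I_j)+Cj\rho$, where $\PP'$ starts from the law at time $\frac12$. The intervals $I_j$ are disjoint, and averaging over $j$ gives~\eqref{eq:hit}.

By symmetry, it suffices to bound the probability that $z^1+W^1$ comes within $10\eps$ of $K^2_W$ by time $t_1$ and (cross) fails. Condition on $W^2$. Outside an event of probability $C\eps^{1/2}$, we have $\diam K^2_W\ge\eps^{1/4}$. Let $\tau$ be the first time that $z^1+W^1$ is within $10\eps$ of $K^2_W$, and let $y$ be its position then. By~\eqref{eq:hit}, we may assume that $\tau\le t_1-\eps^{1/2}$. By Markov's inequality, we may also assume that the path leaves $B(y,\eps^{1/2})$ before time $\tau+\eps^{1/2}$. These assumptions cost $C\eps^{1/4}$.

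There is $c>0$ with the following property. With probability at least $c$, a Brownian motion started at distance $R$ from $y$ draws, before leaving $B(y,4R)$, a curve such that every continuous path uniformly within $cR$ of it separates $B(y,R/4)$ from the complement of $B(y,5R)$. Indeed, it suffices to follow closely a fixed curve that goes round $y$ and crosses itself transversally. Apply this with $R=4^j\eps^{3/4}\le\eps^{1/2}/4$, $j\ge0$. By the strong Markov property, one of these trials succeeds with probability at least $1-C\eps^\alpha$.

Suppose that this happens, and perturb $(\gamma,W)$ as in (cross). The first path moves by at most $2\eps\le cR$. The perturbed set $K^2_W$ is connected, meets $B(y,R/4)$, and has diameter greater than $10R$. So the two intersect, and (cross) holds.
\end{proof}

\begin{proposition}\label{prop:holder}
Fix $\Lambda\ge1$. If $1\le t\le t'\le\Lambda t$ and $d(\gamma,\gamma')\le1$, then
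\[
|q_{t,t'}(\gamma)-q_{t,t'}(\gamma')|\le C\,t^{-\xi/2}(1+|\gamma|)^\xi\,d(\gamma,\gamma')^\alpha .
\]
\end{proposition}

\begin{proof}
Let $\eps=d(\gamma,\gamma')$. If $t\le2\max\{1,|\gamma|^2\}$, Lemma~\ref{lem:stable} and scaling bound the difference by $C\eps^\alpha$, which is enough. Otherwise, scaling reduces the claim to $|\gamma|\le1$ and $t\ge2$.

Extend $\gamma$ and $\gamma'$ by the same $W$, so that the extensions remain within distance $\eps$. Use the steps $[\tau_j,\tau_{j+1}]$, $j<J$, of Lemma~\ref{lem:BMmoment}, where $\tau_J\in(t/4,t/2]$, followed by a last step from $\tau_J$ to the times $t,t'$. Suppose that $\gamma$ survives and $\gamma'$ does not. Then the step $j$ in which $\gamma'$ is killed is not $\eps$-stable for $\gamma(\tau_j)$. Given the past, this has probability at most $C(\eps2^{-j/2})^\alpha$.

For $j<J$, the probability of surviving the later steps is at most $Ct^{-\xi/2}|\gamma(\tau_{j+1})|^\xi$ by~\eqref{eq:qupper}. For $j=J$ we use instead $1\le Ct^{-\xi/2}2^{J\xi/2}$. The Cauchy--Schwarz inequality for the increment in step $j$ now gives
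\[
q_{t,t'}(\gamma)-q_{t,t'}(\gamma')\le Ct^{-\xi/2}\sum_{j=0}^J(\eps2^{-j/2})^{\alpha/2}\,\E\bigl[(2^{j/2}+|\gamma(\tau_j)|)^\xi;A_{\tau_j}\bigr].
\]
The expectations are bounded by Lemma~\ref{lem:BMmoment}. Exchange $\gamma$ and $\gamma'$ to finish.
\end{proof}

\subsection{Convergence}

Fix $\lambda\ge1$. For $\tau\ge2$ define
\[
F_\tau=\tau^{\xi/2}q_{\tau-1,\lambda\tau-1},\qquad
\cT_\tau f(\gamma)=\tau^{\xi/2}\,\E\bigl[f\bigl(\gamma(\tau-1)/\sqrt\tau\bigr);A_{\tau-1}\bigr].
\]
Then $\cT_{\tau'}\cT_\tau=\cT_{\tau\tau'}$ and $\cT_{\tau'}F_\tau=F_{\tau\tau'}$. Results like the next one are known for paths stopped on circles~\cite{Law95,LSWa,LV}. We need deterministic times, so we give a proof. It follows the classical argument for positive operators with precompact orbits.

\begin{proposition}\label{prop:BMlimit}
For every $\gamma\in\cD$, the limit $\lim_{\tau\to\infty}F_\tau(\gamma)$ exists. In particular, there is $\kappa>0$ such that $t^{\xi/2}q_{t,t}(\gamma^x)\to\kappa|x|^\xi$ for $x\ne0$.
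\end{proposition}

\begin{proof}
\emph{An eigenfunction and an eigenmeasure.} Let $\mathcal C$ be the space of continuous functions on $\cS$ bounded by a multiple of $(1+|\gamma|)^\xi$. Give it the norm $\sup|f|/(1+|\gamma|)^s$. By Lemma~\ref{lem:stable}, $\cT_\tau$ preserves $\mathcal C$. By Lemma~\ref{lem:BMmoment}, the operators $\cT_\tau$ are uniformly bounded, and for fixed $\gamma$ the measures $f\mapsto\cT_\tau f(\gamma)$ have uniformly bounded mass and $s$-th moment. By~\eqref{eq:qupper} and Proposition~\ref{prop:holder}, the functions $F_\tau$ and their averages form a relatively compact subset of $\mathcal C$.

Fix $|e|=1$. Along a sequence $R\to\infty$, we obtain $H\in\mathcal C$ and a finite measure $\mathfrak m$ such that
\[
\frac1{\log R}\int_2^RF_\tau\frac{d\tau}\tau\to H,\qquad
\frac1{\log R}\int_2^R\cT_\tau f(\gamma^e)\frac{d\tau}\tau\to\mathfrak m(f)\quad(f\in\mathcal C).
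\]
Then $\cT_\tau H=H$, $\mathfrak m(\cT_\tau f)=\mathfrak m(f)$, and $\mathfrak m(F_\tau)=\mathfrak m(H)=H(\gamma^e)$. The last number is positive by Theorem~\ref{thm:LSW}.

Let $\cS_0$ be the closed set of limits of sequences in $\cD$ along which $\dist(K^1,K^2)\to0$. For $\gamma\in\cD$, every limit point as $\tau\to\infty$ of the measures $f\mapsto\cT_\tau f(\gamma)$ is supported in $\cS_0$. So is $\mathfrak m$.

\emph{Accessibility.} We claim the following. Let $f\in\mathcal C$ be nonnegative, translation invariant, and positive somewhere on $\cS_0$. If $H(\gamma)>0$, then $\cT_\tau f(\gamma)>0$ for all large $\tau$.

Let $B$ be an open disc centred at $0$ that contains $K^1\cup K^2$. We have $F_\tau(\gamma)\ge H(\gamma)/2$ for arbitrarily large $\tau$, whereas the probability of remaining in $B$ decays exponentially in time. So there are paths from $z^1,z^2$, stopped on reaching $\partial B$, with $\sep>0$.

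By the definition of $\cS_0$, there are $\rho>0$ and $\widehat\gamma=(\widehat K^1,\widehat z^1;\widehat K^2,\widehat z^2)\in\cD$ such that $\dist(\widehat K^1,\widehat K^2)<\rho$ and $f>0$ on the $2\rho$-ball about $\widehat\gamma$. Let $y^i\in\widehat K^i$ realise this distance. The closed disc $\widehat B$ with diameter $[y^1,y^2]$ meets $\widehat K^i$ only at $y^i$. Translate $\widehat\gamma$ so that $\widehat B$ is centred at $0$.

For large $\tau$, the disc $\tau^{-1/2}\overline B$ lies in the interior of $\widehat B$. Join the ends of the two rescaled paths to $y^1$ and $y^2$ by disjoint arcs in the annulus between these discs. Continue from $y^i$ along a polygonal path in a thin neighbourhood of $\widehat K^i$, which passes near every point of $\widehat K^i$ and ends at $\widehat z^i$. If the neighbourhoods are thin enough, $\sep$ remains positive and the final configuration is within $\rho$ of $\widehat\gamma$. The conditions $\sep>0$ and $f>0$ are open, and Wiener measure has full support. This proves the claim.

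\emph{Conclusion.} Let $g_\tau=F_\tau-H$. Then $\mathfrak m(g_\tau)=0$ and $\mathfrak m(|g_{\tau\tau'}|)\le\mathfrak m(|g_\tau|)$, so $\mathfrak m(|g_\tau|)$ converges. Let $g$ be a limit point of $g_\tau$ as $\tau\to\infty$. It is translation invariant, $\mathfrak m(g^+)=\mathfrak m(g^-)$, and $\mathfrak m(|\cT_\tau g|)=\mathfrak m(|g|)=\mathfrak m(\cT_\tau|g|)$. Hence
\begin{equation}\label{eq:disjoint}
\min\{\cT_\tau g^+,\cT_\tau g^-\}=0\quad\text{$\mathfrak m$-a.e., for all integers }\tau\ge2.
\end{equation}
Suppose that one of $g^\pm$ is positive somewhere on $\cS_0$. Since $\mathfrak m(H>0)>0$, the claim and the invariance of $\mathfrak m$ show that it has positive integral. Then both have positive integral, so both are positive somewhere on $\cS_0$. The claim now contradicts~\eqref{eq:disjoint}. Thus $g=0$ on $\cS_0$.

For $\gamma\in\cD$ we have $|g_{\tau\tau'}(\gamma)|\le\cT_{\tau'}|g_\tau-g|(\gamma)+\cT_{\tau'}|g|(\gamma)$. The second term tends to $0$ as $\tau'\to\infty$. The first is small, uniformly in $\tau'$, for a suitable $\tau$. So $F_\tau(\gamma)\to H(\gamma)$. The last assertion follows from the case $\lambda=1$ by scaling and rotation.
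\end{proof}

\section{Proofs for flows}\label{sec:flows}

\subsection{Survival weights}

For a pair $w$ of continuous paths on compact intervals, define the \emph{signed gap}
\[
\gap(w)=\dist(w^1,w^2)-\inf\{\|w-w'\|:\ w'^1\text{ and }w'^2\text{ have disjoint ranges}\},
\]
where $\dist$ is the distance between the ranges. At most one of the two terms is nonzero, and $\gap>0$ exactly when the ranges are disjoint. The function $\gap$ is $3$-Lipschitz and does not increase when the paths are prolonged.

Let $\gap_{t_1,t_2}$ and $\gamma_{t_1,t_2}\in\cS$ be the signed gap and the configuration of the legs $w^i$ restricted to $[0,t_i]$; the marked points are the endpoints. We write a single index when $t_1=t_2$. Put
\[
G_{t_1,t_2}=\varrho\,\psi(\gap_{t_1,t_2}),
\]
where $\psi$ is one of the three functions $\psi_-\le\psi_0\le\psi_+$ given by
\[
\psi_-(y)=\min\{y^+,1\},\qquad\psi_0=\one_{(0,\infty)},\qquad\psi_+(y)=\min\{(y+1)^+,1\}.
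\]
We use $\psi_0$ only under the nondegeneracy condition
\begin{equation}\label{eq:R}\tag{R}
\PP\bigl(|\gap_n|\le\theta^{k_n/2}\bigr)=O(n^{-j})\quad\text{for every }j\ge1.
\end{equation}
A tilde denotes the same object for the copy in Proposition~\ref{prop:decouple}. Part (a) of that proposition gives
\begin{equation}\label{eq:QL}
\E|G_n-\wt G_n|=O(n^{-j})\quad\text{for every }j\ge1.
\end{equation}
For $\psi_\pm$ this follows from Lipschitz continuity, with constants independent of $x$ and $a$. For $\psi_0$, use~\eqref{eq:R} and Markov's inequality for the event $|\gap_n-\wt\gap_n|>\theta^{k_n/2}$.

Below, constants may depend on $\lambda$, on $\eps_0$, and on the constants in~\eqref{eq:QL}, but not otherwise on $x$ or $a$. Define
\[
U_n=n^{\xi/2}\,\E G_n,\qquad V_n=n^{\xi/2}\,\E\bigl[G_n(|\gamma_n|/\sqrt n)^s\bigr].
\]

\subsection{Replacing one scale}

\begin{lemma}\label{lem:step}
Let $n\ge n_*$, $t_1,t_2\in[1,4\lambda]$ and $N_i=n+nt_i$. Suppose that $|f(\gamma)|\le(1+|\gamma|)^\xi$, and that $|f(\gamma)-f(\gamma')|\le(1+|\gamma|)^\xi d(\gamma,\gamma')^\alpha$ when $d(\gamma,\gamma')\le1$. Then
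\[
n^{\xi/2}\Bigl|\E\bigl[G_{N_1,N_2}f(\gamma_{N_1,N_2}/\sqrt n)\bigr]-\E\bigl[G_n(L_{t_1,t_2}f)(\gamma_n/\sqrt n)\bigr]\Bigr|\le Cn^{-\delta}(1+U_n+V_n).
\]
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:decouple} with $\Lambda=4\lambda$. Let $D_0=\max_i\sup_{t\le n}|w^i-\wt w^i|$, and put
\[
\bar\gamma=\frac{\wt\gamma_n}{\sqrt n},\quad
\bar W^i(t)=\frac{W^i(nt)}{\sqrt n}\ \ (t\le t_i),\quad
\bar D=\frac{D_0+D+D'}{\sqrt n},\quad
Y=1+|\bar\gamma|+\|\bar W\|+\bar D .
\]
By~\eqref{eq:moments}, $\|Y\|_s\le C$. So the left side is at most $Cn^{\xi/2}$, and we may assume that $n$ is large.

Consider the finite measure $d\QQ=n^{\xi/2}\wt G_n\,d\PP$, and let $R=1+U_n+V_n$. The mass of $\QQ$ is $U_n$, and $\int|\bar\gamma|^s\,d\QQ=V_n$. The pair $(W,D')$ is independent of $(\wt G_n,\bar\gamma)$. The variables $D_0,D$ need not be, but $s>\xi$ gives
\[
\int\bigl((D_0+D)/\sqrt n\bigr)^s\,d\QQ\le Cn^{(\xi-s)/2}k_n^s\le Cn^{-\delta}.
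\]
Therefore
\begin{equation}\label{eq:Qbounds}
\int\bar D^s\,d\QQ\le Cn^{-\delta}R,\qquad\int Y^s\,d\QQ\le CR .
\end{equation}
Let $\eps=n^{-\delta/(2s)}$, so that $\eps\sqrt n\ge4$. Let $B$ be the union of $\{\bar D>\eps/2\}$ and the exceptional event of Lemma~\ref{lem:stable} for $(\bar\gamma,\bar W)$. Then $\QQ(B)\le C(n^{-\delta/2}+\eps^\alpha)R$.

Let $A=\{\sep(\bar\gamma,\bar W)>0\}$. We claim that
\begin{equation}\label{eq:claim}
G_{N_1,N_2}=G_n\one_A\quad\text{outside }B.
\end{equation}
Suppose first that (cross) holds. Any perturbation of the legs of size at most $1$ is, after rescaling, an $\eps$-perturbation of $(\bar\gamma,\bar W)$. So $\gap_{N_1,N_2}\le-1$ and both sides of~\eqref{eq:claim} vanish.

Suppose next that (far) holds. Then $A$ occurs, and the part of each leg after time $n$ is at distance greater than $9$ from the whole of the other leg. If $\gap_n>0$, then $\min\{\gap_{N_1,N_2},1\}=\min\{\gap_n,1\}$. If $\gap_n\le-1$, both sides of~\eqref{eq:claim} vanish. If $-1<\gap_n\le0$, take any perturbation of size less than $1$ that separates the legs on $[0,n]$, and continue it by translating the later parts. It still separates them, so $\gap_{N_1,N_2}=\gap_n$. This proves~\eqref{eq:claim}.

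We always have $G_{N_1,N_2}\le G_n$ and $d(\gamma_{N_1,N_2}/\sqrt n,\bar\gamma\oplus\bar W)\le\bar D$. Hence
\[
\bigl|G_{N_1,N_2}f(\gamma_{N_1,N_2}/\sqrt n)-\wt G_n\one_Af(\bar\gamma\oplus\bar W)\bigr|
\le CY^\xi\bigl(\wt G_n(\eps^\alpha+\one_B)+|G_n-\wt G_n|\bigr).
\]
Multiply by $n^{\xi/2}$ and take expectations. By H\"older's inequality for $\QQ$ and~\eqref{eq:Qbounds}, the terms with $\wt G_n$ contribute at most $C\eps^\alpha R+CR^{\xi/s}\QQ(B)^{1-\xi/s}$. By H\"older's inequality for $\PP$ and~\eqref{eq:QL}, the last term contributes $O(n^{-1})$. Finally, independence gives
\[
\E[\wt G_n\one_Af(\bar\gamma\oplus\bar W)]=\E[G_n(L_{t_1,t_2}f)(\gamma_n/\sqrt n)].
\]
The statement follows after decreasing $\delta$.
\end{proof}

\begin{lemma}\label{lem:V}
For $n\ge n_*$ we have $V_{2n}^{1/s}\le2^{(\xi-s)/(2s)}V_n^{1/s}+C(1+U_n)^{1/s}$.
\end{lemma}

\begin{proof}
We have $G_{2n}\le G_n$ and $|\gamma_{2n}|\le|\gamma_n|+Y'$, where $Y'=\max_i\sup_{t\le n}|W^i(t)|+D+D'$ satisfies $\|Y'\|_2\le C\sqrt n$. Since $s<2$, H\"older's inequality and~\eqref{eq:QL} allow us to replace $G_n$ by $\wt G_n$ in $n^{(\xi-s)/2}\E[G_nY'^s]$ with a bounded error. Arguing as for~\eqref{eq:Qbounds}, this quantity is then at most $C(1+U_n)$. Apply Minkowski's inequality for the measure $G_n\,d\PP$.
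\end{proof}

\subsection{Summing over scales}

Let $n_k=2^kn_*$. For $t\ge2n_k$, define
\[
\Phi_k(t)=t^{\xi/2}\,\E\bigl[G_{n_k}\,q_{t-n_k,\lambda t-n_k}(\gamma_{n_k})\bigr]
=n_k^{\xi/2}\,\E\bigl[G_{n_k}F_{t/n_k}(\gamma_{n_k}/\sqrt{n_k})\bigr].
\]
This is the normalised survival weight when the dynamics is used for $n_k$ laps and Brownian motion afterwards. By~\eqref{eq:qupper} and~\eqref{eq:moments}, $\Phi_0(t)\le Cn_*^{\xi/2}$.

\begin{proposition}\label{prop:main}
For all $k\ge0$ and $t\ge2n_k$,
\[
\bigl|t^{\xi/2}\,\E G_{t,\lambda t}-\Phi_k(t)\bigr|\le Cn_*^{\xi/2}n_k^{-\delta}.
\]
\end{proposition}

\begin{proof}
Choose $J$ with $t/n_J\in[2,4)$. For $j<J$, apply Lemma~\ref{lem:step} with $n=n_j$, $t_1=t_2=1$ and $f(\gamma)=2^{\xi/2}F_{t/n_{j+1}}(\gamma/\sqrt2)$. Up to a constant factor, $f$ is admissible by~\eqref{eq:qupper} and Proposition~\ref{prop:holder}. Since $L_{1,1}f=F_{t/n_j}$, the lemma bounds $|\Phi_{j+1}(t)-\Phi_j(t)|$. For the last step take $n=n_J$, $N_1=t$, $N_2=\lambda t$ and the constant function $f=(t/n_J)^{\xi/2}$. Adding the estimates gives
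\begin{equation}\label{eq:telescope}
\bigl|t^{\xi/2}\,\E G_{t,\lambda t}-\Phi_k(t)\bigr|\le C\sum_{j=k}^Jn_j^{-\delta}(1+U_{n_j}+V_{n_j}).
\end{equation}

Let $R_j=n_*^{\xi/2}+\max_{i\le j}U_{n_i}$. We have $R_0+V_{n_0}\le Cn_*^{\xi/2}$. Since $s>\xi$, Lemma~\ref{lem:V} gives $V_{n_j}\le CR_j$. Now take $\lambda=1$, $k=0$ and $t=n_{J+1}$ in~\eqref{eq:telescope}. We obtain
\[
R_{J+1}\le Cn_*^{\xi/2}+C\sum_{j\le J}n_j^{-\delta}R_j .
\]
The series $\sum_jn_j^{-\delta}$ converges, so the discrete Gronwall inequality yields $\sup_jR_j\le Cn_*^{\xi/2}$. Insert this into~\eqref{eq:telescope}.
\end{proof}

We now return to the time of the flow. Let $P(t)$ be the probability that the two trajectories are disjoint when they are run for times $t$ and $\lambda t$. Thus $P(t)=\cP_x(t)$ in Case A with $\lambda=1$, and $P(t)=\cQ_a(t,\lambda t)$ in Case B. Let $\widehat P(t)=\E[\varrho\,\psi_0(\gap_{t,\lambda t})]$. By monotonicity and the bound on the clocks in~\eqref{eq:moments}, for $\eps\in(0,1)$,
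\begin{equation}\label{eq:clock}
\widehat P((1+\eps)t)-C_\eps t^{-s/2}\le P(t)\le\widehat P((1-\eps)t)+C_\eps t^{-s/2}.
\end{equation}
As $s>\xi$, the functions $t^{\xi/2}P(t)$ and $t^{\xi/2}\widehat P(t)$ have the same upper and lower limits.

\begin{proposition}\label{prop:limit}
If~\eqref{eq:R} holds, then $t^{\xi/2}P(t)$ has a finite limit, for every $\lambda\ge1$.
\end{proposition}

\begin{proof}
Take $\psi=\psi_0$. On $\{G_{n_k}>0\}$ we have $\gamma_{n_k}\in\cD$. By Proposition~\ref{prop:BMlimit}, \eqref{eq:qupper} and dominated convergence, $\Phi_k(t)$ has a finite limit as $t\to\infty$. By Proposition~\ref{prop:main}, the upper and lower limits of $t^{\xi/2}\widehat P(t)$ differ by at most $Cn_*^{\xi/2}n_k^{-\delta}$. Let $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:two}}

We use the following consequence of degree theory. Let $I_1,I_2$ be affine paths on compact intervals.
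\begin{equation}\label{eq:degree}
\parbox{0.85\textwidth}{If $0$ lies in the parallelogram $I_1-I_2$, at distance greater than $2\eps$ from its boundary, then any two continuous paths uniformly within $\eps$ of $I_1$ and $I_2$ intersect.}
\end{equation}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:two}}]
We are in Case A with $\lambda=1$.

(i) Proposition~\ref{prop:main} with $\psi_+$ and $k=0$ gives $\widehat P(t)\le Cn_*^{\xi/2}t^{-\xi/2}$ for $t\ge2n_*$. For smaller $t$ this is trivial. Apply~\eqref{eq:clock} with $\eps=1/2$.

(ii) Fix a small $\eps_0$, let $|x|$ be large, and take $\psi=\psi_\pm$. By Proposition~\ref{prop:main},
\[
t^{\xi/2}\,\E G_t=\Phi_0(t)+O_{\eps_0}(|x|^{\xi-2\delta})\qquad(t\ge2n_*).
\]
Let $Y=d(\gamma_{n_*},\gamma^x)/|x|$. By~\eqref{eq:moments}, $\|Y\|_s\le C\sqrt{\eps_0}$, with $C$ independent of $\eps_0$. On $\{Y\le1/4\}$ we have $G_{n_*}=\varrho$. On this event use Proposition~\ref{prop:holder}, rescaled by $|x|$, and on its complement use~\eqref{eq:qupper}. For large $t$ this gives
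\[
\bigl|\Phi_0(t)-t^{\xi/2}q_{t-n_*,t-n_*}(\gamma^x)\bigr|\le C|x|^\xi\,\E[Y^\alpha+Y^\xi]\le C|x|^\xi\eps_0^{\alpha/2},
\]
again with $C$ independent of $\eps_0$. The second term on the left tends to $\kappa|x|^\xi$ by Proposition~\ref{prop:BMlimit}. Since $\psi_-\le\psi_0\le\psi_+$, it remains to let $t\to\infty$, then $|x|\to\infty$, then $\eps_0\to0$. Undoing the normalisation replaces $x$ by $\Sigma^{-1/2}x$.

(iii) By Proposition~\ref{prop:limit}, it suffices to check~\eqref{eq:R} for almost every $x$. Fix the two orbits, and let $\eps\in(0,1)$ and $\rho=\eps^{1/(1+\eta)}$. Between returns to $X$ the velocity is uniformly $\eta$-H\"older. So leg $i$, up to lap $n$, splits into at most $C(1+\beta^i(n))/\rho$ arcs, each uniformly within $C\eps$ of an affine path of length at most $C\rho$.

Each pair of arcs, one from each leg, determines a parallelogram of perimeter at most $C\rho$, namely the set of $x$ for which the affine paths meet. If $x$ is at distance greater than $C'\eps$ from all of these, then $\gap_n>\eps$. If $x$ lies in one of them, at distance greater than $C'\eps$ from its boundary, then $\gap_n<-\eps$ by~\eqref{eq:degree}. Hence
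\[
\Leb\{x:|\gap_n|\le\eps\}\le C(1+\beta^1(n))(1+\beta^2(n))\,\rho^{-2}\cdot\rho\,\eps .
\]
Taking expectations, $\int\PP(|\gap_n|\le\eps)\,dx\le Cn^2\eps^{\eta/(1+\eta)}$. Therefore
\[
\int\sum_nn^j\,\PP\bigl(|\gap_n|\le\theta^{k_n/2}\bigr)\,dx<\infty\quad\text{for every }j,
\]
and~\eqref{eq:R} holds for almost every $x$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:one}}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:one}}]
We are in Case B with $\lambda=1$. As in part (i) above, $\cQ_a(t,t)\le C_at^{-\xi/2}$ for every $a>0$ and $t\ge a$.

For the lower bound take $\psi=\psi_-$ and $|e|=1$. By Theorem~\ref{thm:LSW} and Proposition~\ref{prop:holder}, there are $\rho\in(0,1/4)$ and $c>0$ such that $q_{t,t}(\gamma)\ge ct^{-\xi/2}$ whenever $t\ge1$ and $d(\gamma,\gamma^e)\le\rho$. Fix $\Lambda$ with $2n_*\le\Lambda a$ for all $a\ge1$. Consider the event that
\[
Z_\zeta[a,\Lambda a]\subset B(\sqrt a\,e,\rho\sqrt a)\qquad\text{and}\qquad Z_\zeta[-\Lambda a,-a]\subset B(0,\rho\sqrt a).
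\]
By stationarity and the WIP, its $\nu$-measure stays bounded away from zero as $a\to\infty$. Also $\beta^i(n_*)\le\Lambda a$ with probability tending to one. When both events occur and $a$ is large, $G_{n_*}=\varrho$ and $d(\gamma_{n_*}/\sqrt a,\gamma^e)\le\rho$. Hence $\Phi_0(t)\ge ca^{\xi/2}$ for large $t$, with $c$ independent of $a$. The error in Proposition~\ref{prop:main} is $O(a^{\xi/2-\delta})$. So $\liminf_tt^{\xi/2}\cQ_a(t,t)>0$ for large $a$.

Finally, invariance of $\nu$ gives
\begin{equation}\label{eq:count}
\cN_a(t)=\int_a^{t-a}\cQ_a(t-u,u)\,du .
\end{equation}
The integrand lies between $\cQ_a(t,t)$ and $C_a\min\{u,t-u\}^{-5/8}$. The bounds on $\cN_a$ follow.
\end{proof}

\section{The Lorentz gas}\label{sec:lorentz}

It remains to check~\eqref{eq:R} for every $x$ and every $a>0$. The normalisation of Section~\ref{sec:dec} changes distances by bounded factors, so we may work in the original coordinates.

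\subsection{Close returns}

For a phase point $\zeta$ with position $y$, let $I_0,I_1,\dots$ be the successive free flights in the plane, where $I_0$ runs from $y$ to the next collision. The convexity argument below is an elementary form of the nonpositive curvature of dispersing billiards exploited in~\cite{BFK}.

\begin{lemma}\label{lem:close}
There are $C,\alpha>0$ such that, for all $j\ge1$ and $\eps\in(0,1)$, the set $\{\zeta:\dist(y,I_j)\le\eps\}$ has measure at most $C\eps^\alpha$, both for $\mu$ and for $\nu$.
\end{lemma}

\begin{proof}
Denote either measure of this set by $p_j(\eps)$. We give one bound for small $j$ and one for large $j$.

The set where $I_0$ is shorter than $\sqrt\eps$ has measure $O(\sqrt\eps)$, and we discard it. Take two trajectories from the same point $y=y_0=y_0'$ that hit the same scatterers, at $y_1,\dots,y_j$ and at $y_1',\dots,y_j'$. Suppose that their next flights pass through points $y_{j+1},y'_{j+1}$ within $\eps$ of $y$. Let $e_i,e_i'$ be the unit directions, and write $y_{i+1}-y_i=l_ie_i$ and $y'_{i+1}-y'_i=l'_ie'_i$.

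The vector $e_i-e_{i-1}$ is a nonnegative multiple of the outer normal at $y_i$, and similarly for the second trajectory. By convexity of the scatterer,
\[
\langle e_i-e_i',\,y_i-y_i'\rangle\ge\langle e_{i-1}-e_{i-1}',\,y_i-y_i'\rangle .
\]
Along the flights,
\[
\langle e_i-e_i',\,y_{i+1}-y_{i+1}'\rangle=\langle e_i-e_i',\,y_i-y_i'\rangle+\tfrac12(l_i+l_i')|e_i-e_i'|^2 .
\]
Combining these for $i\le j$ gives $\sqrt\eps\,|e_0-e_0'|^2\le\langle e_j-e_j',y_{j+1}-y_{j+1}'\rangle\le4\eps$. So, for each sequence of scatterers, the admissible initial directions form a set of diameter at most $2\eps^{1/4}$. There are at most $C^j$ sequences, because the horizon is finite. Given $y$, the direction has bounded density. Therefore
\begin{equation}\label{eq:smallj}
p_j(\eps)\le C^j\eps^{1/4}.
\end{equation}

Now let $\rho\in[\eps,1)$ and let $z$ be a point of the torus. For a collision $x\in X$, define $f_z(x)\in[0,1]$ as a Lipschitz cutoff of the distance on the torus from $z$ to the flight leaving $x$, equal to $1$ up to distance $3\rho$ and to $0$ beyond $4\rho$. Its dynamical H\"older norm is $O(\rho^{-1})$. Since $\mu$ is proportional to the invariant measure on lines, $\int f_z\,d\mu\le C\rho$. Exponential decay of correlations for dynamically H\"older observables (\cite{You} and~\cite[Chapter 7]{CM}) gives $\vartheta\in(0,1)$ such that
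\[
\int f_z\cdot f_z\circ T^j\,d\mu\le C(\rho^2+\rho^{-2}\vartheta^j).
\]
If $y$ is within $\rho$ of $z$ and $\dist(y,I_j)\le\eps$, then $f_z(x)f_z(T^jx)=1$, where $x$ is the last collision of $\zeta$. For $\mu$, cover the boundaries of the scatterers by $O(\rho^{-1})$ discs of radius $\rho$. For $\nu$, cover the torus by $O(\rho^{-2})$ such discs, and note that a flight spends time $O(\rho)$ in each. In both cases $p_j(\eps)\le C(\rho+\rho^{-3}\vartheta^j)$. With $\rho=\max\{\eps,\vartheta^{j/4}\}$,
\begin{equation}\label{eq:largej}
p_j(\eps)\le C(\eps+\vartheta^{j/4}).
\end{equation}
Use~\eqref{eq:smallj} when $C^j\le\eps^{-1/8}$, and~\eqref{eq:largej} otherwise.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lorentz}}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:lorentz}}]
Up to lap $n$, the legs are polygonal paths whose vertices are their starting points and collision points. If $|\gap_n|\le\eps$, then a vertex of one leg is within $4\eps$ of the other leg. Indeed, the distance between two disjoint segments is attained at an endpoint of one of them. And if two segments meet while each endpoint is farther than $4\eps$ from the other segment, then $\gap_n\le-2\eps$ by~\eqref{eq:degree}.

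The number of flights in the first $n$ laps has mean $O(n)$. So it is at most $J=\eps^{-\alpha/4}$ outside an event of probability $Cn\eps^{\alpha/4}$. Since $r$ and $\varrho$ are bounded above and below, the $k$-th collision before or after time $0$ has a bounded density with respect to $\mu$, uniformly in $k$. The phase point at the start of a leg has a bounded density with respect to $\nu$. We claim that a given vertex of one leg is within $4\eps$ of a given edge of the other with probability at most $C\eps^\alpha$.

In Case A, condition on the other leg. The curvature does not vanish, so the boundaries of the scatterers meet the $4\eps$-neighbourhood of an edge in a set of length $O(\sqrt\eps)$. The neighbourhood itself has area $O(\eps)$. Projecting to the torus gives the claim for collision points and for starting points.

In Case B, let $4\eps<2a$. If the vertex and the edge belong to the same free flight, they are at distance at least $2a$. Otherwise the edge lies in a flight $I_j$, $j\ge1$, of the phase point at the vertex or of its time reversal. Time reversal preserves $\mu$ and $\nu$, so the claim follows from Lemma~\ref{lem:close}.

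Summing over $O(J^2)$ pairs, we get in both cases $\PP(|\gap_n|\le\eps)\le Cn\eps^{\alpha/4}$ for small $\eps$. This implies~\eqref{eq:R}. Proposition~\ref{prop:limit} now gives the limits of $t^{5/8}\cP_x(t)$ and of $t^{5/8}\cQ_a(t,\lambda t)$ for $\lambda\ge1$. The two legs play symmetric roles, so the same holds for $\lambda<1$. By~\eqref{eq:count},
\[
t^{-3/8}\cN_a(t)=\int_{a/t}^{1-a/t}t^{5/8}\cQ_a((1-u)t,ut)\,du .
\]
The integrand converges for each $u\in(0,1)$ and is bounded by $C_a\min\{u,1-u\}^{-5/8}$, so the integral converges. Positivity for large $|x|$ and $a$ follows from Theorems~\ref{thm:two}(ii) and~\ref{thm:one}.
\end{proof}

\end{document}
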